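\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Cl}{\mathcal C}
\newcommand{\tg}{\tilde g}
\allowdisplaybreaks

\begin{document}

\title{Lace expansion for the random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random-cluster model with any cluster weight $1\le q\le2$ has a continuous phase transition with mean-field exponents, on $\Z^d$ for large $d$ and on sufficiently spread-out lattices for every $d>6$. In the spread-out case the critical two-point function is asymptotic to a multiple of the random walk Green's function. The proof rests on a walk representation of the two-point function, which gives a Simon--Lieb inequality on every graph and a convergent lace expansion.
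\end{abstract}

\maketitle

\section{Introduction}

Brydges and Spencer \cite{BS} invented the lace expansion for weakly self-avoiding walk. Hara and Slade \cite{HS} turned it into a proof of mean-field behaviour for high-dimensional percolation, and Sakai \cite{Sa} did the same for the Ising model. A proof of this kind has two halves. First one derives a convolution equation for the two-point function and bounds its coefficients by diagrams, and then one solves the equation by a bootstrap. The second half has become short. Bolthausen, van der Hofstad and Kozma \cite{BHK} reduced it to an inversion in a Banach algebra (see \cite{HHS,LS} for other treatments), and there are now approaches that avoid the equation altogether \cite{DP,DMPS}. The first half is where the model enters. Each of these methods needs a correlation inequality, such as the BK inequality for percolation or the inequalities that random currents provide for the Ising model.

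Percolation and the Ising model are the cases $q=1$ and $q=2$ of the random-cluster model. A well-known conjecture \cite[Section 6.4]{Gr} states that in high dimensions its phase transition is continuous for $q\le2$ and discontinuous for $q>2$, as it is on the complete graph \cite{BGJ}. Discontinuity is known for each integer $q\ge3$ once the dimension or the range is large \cite{BC,GM}. Continuity is known in the plane for $1\le q\le4$ \cite{DST}. For $d\ge3$ it is known for $q=2$ \cite{ADS} and for $q=1$ (see \cite{HS} for high dimensions and the recent preprint \cite{OAI} in general). We know of no proof for any $1<q<2$ in any dimension $d\ge3$. For these $q$ the BK inequality is false, and there is no spin system to which random currents or reflection positivity could be applied.

Here we prove the continuity half of the conjecture for all $1\le q\le2$ in high dimensions, and compute the critical exponents. The starting point is an identity describing the effect of a single edge. It is a combination of an Ising-like term and a percolation-like term with coefficients $q-1$ and $2-q$, so it is a convex combination exactly when $1\le q\le2$. Iterating it expresses the two-point function as a sum over walks with positive weights. For $q=2$ this is a form of the backbone expansion \cite{Ai,AF}, and for $q=1$ it is a depth-first search. Running the walk in two graphs at once gives both the missing inequality and the expansion.

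\section{Definitions and statement of the theorem}

Let $H$ be a finite graph, possibly with multiple edges, with parameters $p_e\in[0,1)$. The random-cluster measure $\phi_H$ gives a set $\omega$ of open edges a probability proportional to $q^{k(\omega)}\prod_{e\in\omega}p_e/(1-p_e)$, where $k(\omega)$ is the number of clusters. Throughout, $1\le q\le2$. We write $\Cl_x$ for the vertex set of the cluster of $x$, and
\[
t_e=\frac{p_e}{p_e+q(1-p_e)},\qquad \tau_H(x,y)=\phi_H(x\lr y),\qquad \tau_H(x,y,z)=\phi_H(x\lr y\lr z).
\]
These functions are $0$ if one of their arguments is not a vertex of $H$. The graph $H\setminus S$ is obtained by deleting the vertices in $S$ and their edges.

We consider two graphs on $\Z^d$, each with a single parameter $p$.
\begin{itemize}
\item The \emph{nearest-neighbour} graph. Here $N=2d$, and $D$ is the uniform distribution on the neighbours of $0$.
\item The \emph{spread-out} graph, where $x\sim y$ if $0<\|x-y\|_\infty\le L$. Here $N=(2L+1)^d$, and $D$ is uniform on $\{\|x\|_\infty\le L\}$, the origin included.
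\end{itemize}
Let $G=\sum_{n\ge0}D^{*n}$ be the Green's function. Let $\phi^0_p$ and $\phi^1_p$ be the free and wired infinite-volume measures, and put
\[
\tau_p(x)=\phi_p^0(0\lr x),\quad \chi(p)=\sum_x\tau_p(x),\quad \xi(p)^2=\frac1{\chi(p)}\sum_x|x|^2\tau_p(x),\quad\theta(p)=\phi^1_p(0\lr\infty).
\]
The critical point is $p_c=\sup\{p\colon\theta(p)=0\}$.

\begin{thm*}[Continuity and mean-field behaviour]
There exist $d_0$ and $L_0(d)$ such that the following holds for all $1\le q\le2$, on the nearest-neighbour graph with $d\ge d_0$ and on the spread-out graph with $d>6$ and $L\ge L_0(d)$.
\begin{enumerate}
\item $\theta(p_c)=0$ and $\phi^0_{p_c}=\phi^1_{p_c}$.
\item In the spread-out case $\tau_{p_c}(x)=(1+O(L^{-d}))G(x)$ uniformly in $x$, and $\tau_{p_c}(x)/G(x)$ converges as $|x|\to\infty$. In the nearest-neighbour case $|\hat\tau_p(k)|\le C/(1-\hat D(k))$ for all $p<p_c$.
\item $\chi(p)\asymp(p_c-p)^{-1}$ and $\xi(p)\asymp(p_c-p)^{-1/2}$ as $p\nearrow p_c$.
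\item If $q<2$, then $\theta(p)\asymp p-p_c$ as $p\searrow p_c$, and $\phi^0_{p_c}(|\Cl_0|\ge n)\asymp n^{-1/2}$.
\end{enumerate}
\end{thm*}

\begin{rem*}
The constants in $\asymp$ may depend on $d$, $L$ and $q$. Part (4) has to exclude $q=2$, where the exponents are different. We will also see that $\chi(p)$ diverges at $p_c$ in \emph{every} dimension; see the remarks at the end of the paper.
\end{rem*}

We use the following standard facts, valid for $q\ge1$ \cite{Gr}. The measure $\phi_H$ satisfies the FKG inequality and is stochastically increasing in the $p_e$ and in $H$. Given the other edges, $e$ is open with probability at least $t_e$. Given $\Cl_x=S$, the configuration outside $S$ has law $\phi_{H\setminus S}$. As a box $\Omega$ increases to $\Z^d$, $\tau_\Omega(x,y)$ increases to $\tau_p(y-x)$. We have $\phi^0_p=\phi^1_p$ for all but countably many $p$, and whenever $\theta(p)=0$. In particular $\theta(p)\le\phi^0_{p'}(0\lr\infty)$ for $p'>p$, and $\chi(p)=\infty$ for $p>p_c$.

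We also use the sharpness theorem of \cite{DRT}: $\tau_p$ decays exponentially for $p<p_c$, and $\theta(p)\ge c(p-p_c)$ for $p>p_c$ close to $p_c$.

\section{Proof}

It is convenient to use the parameter $\lambda=Nt$ in place of $p$, so that $t_{xy}=\lambda D(y-x)$ for $x\ne y$. For a function $f$ on $\Z^d$ we write $f(x,y)=f(y-x)$, and we call $f$ \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. We write $\delta_x$ for the indicator of $x$, and $\delta=\delta_0$. The constants $C$ and $c$ are absolute in the nearest-neighbour case and depend only on $d$ in the spread-out case.

For any $g$ we put $\tg=D*g$. Define
\[
g_p=\sum_{j\ge0}2^{-j}D^{*j}*\tau_p,\qquad T(p)=\sup_x\,(\tg_p*g_p*g_p)(x),\qquad U(p)=\sup_x\Big(\big((1+|\cdot|^2)\tg_p\big)*g_p^{*4}\Big)(x).
\]
Thus $T$ is an open triangle diagram, and $T\le U$. In the spread-out case we also put
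\[
\beta=L^{-d},\qquad\psi_\alpha(x)=L^{-d}(1+|x|/L)^{-\alpha},\qquad \|f\|=\sum_x|f(x)|+\sup_{x\ne0}\frac{|f(x)|}{\psi_d(x)}.
\]
As we recall in Section \ref{sec:banach}, $G$ is comparable to $\delta+\psi_{d-2}$, uniformly in $L$.

\begin{lem}[Simon--Lieb inequality]\label{lem:SL}
Let $H'$ be a subgraph of an arbitrary finite graph $H$, and let $x$ be a vertex of $H'$. Then for every $b$,
\[
\tau_H(x,b)\le\tau_{H'}(x,b)+\sum_{(u,v)}\tau_{H'}(x,u)\,t_{uv}\,\tau_H(v,b),
\]
where the sum is over the oriented edges of $H$ that are not in $H'$.
\end{lem}

For $q=2$ this is the inequality of \cite{Si,Li}, and for $q=1$ it follows from the BK inequality.

\begin{lem}[Lace expansion]\label{lem:lace}
Let $0<p<p_c$ and $\lambda\le2$. In each of the following two cases there are symmetric functions $\Pi_0,\Pi_1$ with
\begin{equation}\label{eq:lace}
\tau_p=\Pi_0+\Pi_1*\tau_p,
\end{equation}
such that $R=|\Pi_0-\delta|+\lambda^{-1}|\Pi_1-\lambda D|$ obeys the stated bound.
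\begin{enumerate}
\item[(a)] The graph is spread-out, $d>6$, $L$ is large and $\tau_p\le3G$. Then $R\le C\beta(\delta+\psi_{2d-4})$.
\item[(b)] The graph is nearest-neighbour, $d$ is large and $U(p)\le d^{-1/4}$. Then $\sum_x(1+|x|^2)R(x)\le Cd^{-1/4}$.
\end{enumerate}
\end{lem}

In both cases put $\mu=\sum_x\Pi_1(x)$. Summing \eqref{eq:lace} gives
\begin{equation}\label{eq:mu}
(1-\mu)\chi(p)=\sum_x\Pi_0(x)=1+o(1),\qquad\mu=\lambda(1+o(1)),
\end{equation}
where $o(1)$ refers to $L\to\infty$ or $d\to\infty$. Hence $0<\mu<1$ and $\lambda\le3/2$.

\begin{lem}[Deconvolution]\label{lem:dec}
In case (a) of Lemma \ref{lem:lace}, let $G_\mu=\sum_n\mu^nD^{*n}$. If $L$ is large, then $\tau_p=f*G_\mu$ for some $f$ with $\|f-\delta\|\le C\beta$, and $|\tau_p-G_\mu|\le C\beta G$.
\end{lem}

\begin{lem}[Consequences of a small triangle]\label{lem:exp}
There is an $\varepsilon_0>0$ such that if $\lambda_c\le2$ and $T(p)\le\varepsilon_0$ for all $p<p_c$, then parts (1) and (4) of the theorem hold, and $\chi(p)\asymp(p_c-p)^{-1}$.
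\end{lem}

Each of the four lemmas gets its own section below. Let us first put them together.

\begin{proof}[Proof of the theorem given Lemmas \ref{lem:SL}--\ref{lem:exp}]
Raising $\lambda$ to $\lambda'\le3$ has the same effect on connections as adding, in parallel to each edge, a new edge with $t\le C(\lambda'-\lambda)/N$. Apply Lemma \ref{lem:SL} to these new edges in a box, sum over $b$, maximise over $x$ and let the box grow. We get
\begin{equation}\label{eq:chiup}
\chi(p')\le\frac{\chi(p)}{1-C(\lambda'-\lambda)\chi(p)}
\end{equation}
whenever the denominator is positive. So $p\mapsto\tau_p$ is continuous in $\ell^1$ for $p<p_c$, $\lambda\le3$. Together with exponential decay, this shows that the function
\[
F(p)=\max\Big\{\frac\lambda2,\ \sup_x\frac{\tau_p(x)}{3G(x)}\Big\}\qquad\text{or}\qquad F(p)=\max\Big\{\frac\lambda2,\ d^{1/4}U(p)\Big\}
\]
is continuous there, in the spread-out and the nearest-neighbour case respectively. We will show that $F(0)\le\frac34$, and that $F(p)\le1$ implies $F(p)\le\frac34$. By continuity we then have $F\le\frac34$ on $[0,p_c)$. This is Slade's bootstrap argument \cite{Sl}.

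\emph{Spread-out case.} Clearly $F(0)\le\frac13$. If $F(p)\le1$, then Lemmas \ref{lem:lace} and \ref{lem:dec} give $\lambda\le\frac32$ and $\tau_p\le(1+C\beta)G$, so $F(p)\le\frac34$. It follows that $g_p\le C(\delta+\psi_{d-2})$ for all $p<p_c$, and so $T(p)\le C\beta$ because $d>6$.

Now let $p\nearrow p_c$. Then $\tau_p\nearrow\tau_{p_c}$. Also $\chi(p)\to\infty$ by \eqref{eq:chiup}, so $\mu\to1$ by \eqref{eq:mu}. Along a subsequence the functions $f$ of Lemma \ref{lem:dec} converge pointwise. By dominated convergence, $\tau_{p_c}=f*G$ with $\|f-\delta\|\le C\beta$, and $|\tau_{p_c}-G|\le C\beta G$. To find the limit of $\tau_{p_c}(x)/G(x)=\sum_yf(y)G(x-y)/G(x)$, recall that $G(x)\sim a|x|^{2-d}$ and split the sum into three parts. The terms with $|y|\le r$ converge to $\sum_{|y|\le r}f(y)$. Those with $|x-y|<\eta|x|$ contribute at most $C\eta^2$ in the limit. The others contribute at most $C\eta^{2-d}\sum_{|y|>r}|f(y)|$. Letting $r\to\infty$ and then $\eta\to0$ shows that the ratio tends to $\sum_yf(y)$.

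\emph{Nearest-neighbour case.} Here we follow \cite{HS}. Assume $F(p)\le1$. Recall that $|k|^2\le Cd(1-\hat D(k))$ on $[-\pi,\pi]^d$. For a symmetric $f$ with $m=\sum_x|x|^2|f(x)|$ we have
\[
|\hat f(0)-\hat f(k)|\le\frac{m|k|^2}{2d},\qquad|\nabla\hat f(k)|\le\frac{m|k|}d\le\frac{Cm}{\sqrt d},\qquad|\nabla^2\hat f(k)|\le m,
\]
where $\nabla^2$ is the Laplacian. By Lemma \ref{lem:lace} and \eqref{eq:mu},
\[
1-\hat\Pi_1\ge(1-\mu)+\lambda(1-o(1))(1-\hat D)\ge c(1-\hat D).
\]
Since $\hat\tau_p=\hat\Pi_0/(1-\hat\Pi_1)$, we obtain
\[
|\hat\tau_p|\le C(1-\hat D)^{-1},\qquad|\nabla\hat\tau_p|\le Cd^{-1/2}(1-\hat D)^{-2},\qquad|\nabla^2\hat\tau_p|\le C(1-\hat D)^{-3}.
\]
The same bounds hold for $\hat g_p=\hat\tau_p/(1-\hat D/2)$. Using $\nabla^2\hat D=-\hat D$, we conclude that
\[
U(p)\le C\int\frac{|\hat D(k)|+1/d}{(1-\hat D(k))^7}\,\frac{dk}{(2\pi)^d}\le Cd^{-1/2}.
\]
The last step uses Cauchy--Schwarz, $\int\hat D^2=1/(2d)$, and the standard fact that $\int(1-\hat D)^{-14}$ stays bounded as $d\to\infty$ \cite[Chapter 5]{HH}. Hence $F(p)\le\frac34$ for large $d$. The same calculation covers $p=0$, where $\tau_p=\delta$.

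In both cases we have proved part (2) and the hypotheses of Lemma \ref{lem:exp}. Only $\xi$ remains. Taking second moments in \eqref{eq:lace} and using \eqref{eq:mu} gives
\[
\xi(p)^2\sum_x\Pi_0(x)=\sum_x|x|^2\Pi_0(x)+\chi(p)\sum_x|x|^2\Pi_1(x).
\]
By Lemma \ref{lem:lace}, this shows that $\xi^2\asymp\chi$ as $p\nearrow p_c$.
\end{proof}

\section{Proof of Lemma \ref{lem:SL}, with a walk}

Let $e=xy$ be an edge of $H$, and write $t=t_e$ and $\phi=\phi_{H-e}$. Opening $e$ multiplies the weight of a configuration of $H-e$ by $qt/(1-t)$ if $x\lr y$ in that configuration, and by $t/(1-t)$ otherwise. So if $\mathcal E$ is an increasing event that depends only on which vertices are connected, then
\begin{equation}\label{eq:edge}
\phi_H(\mathcal E)=\frac{\phi(\mathcal E)+t\,\phi(e\text{ is pivotal for }\mathcal E)+(q-1)t\,\phi(\mathcal E,\,x\lr y)}{1+(q-1)t\,\phi(x\lr y)}.
\end{equation}
For $\mathcal E=\{x\lr b\}$, the coefficient of $t$ in the numerator is
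\begin{equation}\label{eq:convex}
\phi(y\lr b,\,y\nlr x)+(q-1)\phi(y\lr b,\,y\lr x)=(q-1)\phi(y\lr b)+(2-q)\phi(y\lr b,\,y\nlr x).
\end{equation}
This is the convex combination mentioned in the introduction.

List the edges at $x$ in any order as $e_i=xy_i$, $1\le i\le k$, and put $t_i=t_{e_i}$,
\[
H_i=H-\{e_1,\dots,e_i\},\qquad W_i=\prod_{j\le i}\big(1+(q-1)t_j\tau_{H_j}(x,y_j)\big)^{-1}.
\]
Let $X_i$ be a random set of vertices. With probability $q-1$ it is empty, and with probability $2-q$ it is a sample of $\Cl_x$ under $\phi_{H_i}$. For $e=e_1$, the right side of \eqref{eq:convex} equals $\E\tau_{H_1\setminus X_1}(y_1,b)$. Removing the edges at $x$ one after the other, we get
\begin{equation}\label{eq:jump}
\tau_H(x,\cdot)=W_k\delta_x+\sum_iW_it_i\,\E\tau_{H_i\setminus X_i}(y_i,\cdot).
\end{equation}

We read \eqref{eq:jump} as one step of a weighted \emph{walk}. From the state $(x,H)$ it jumps to the random state $(y_i,H_i\setminus X_i)$ with weight $W_it_i$. Jumps with $y_i\in X_i$ are discarded. The weight of a trajectory is the product of the weights and the probabilities of its jumps, and trajectories of length $0$ are allowed. Every jump removes an edge, so there are finitely many trajectories. The \emph{trace} of a trajectory consists of the vertices from which it has jumped and the sets $X_i$ that it has deleted.

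Now let $H'\subset H$, and write $\Delta_{H',H}=\tau_H-\tau_{H'}\ge0$. Let $x\in H'$, and order the edges of $H$ at $x$ so that those not in $H'$ come first. Put $t_i'=t_i\one\{e_i\in H'\}$ and $H_i'=H'\cap H_i$, and define $W_i'$ and $X_i'$ from these as above. By monotonicity $W_i\le W_i'$, and we may couple so that $X_i'\subset X_i$. Subtracting the two copies of \eqref{eq:jump} gives the identity on which the rest of the paper is based:
\begin{equation}\label{eq:diff}
\begin{split}
\Delta_{H',H}(x,\cdot)={}&(W_k-W_k')\delta_x+\sum_i(W_it_i-W_i't_i')\,\E\tau_{H_i\setminus X_i}(y_i,\cdot)\\
&-\sum_iW_i't_i'\,\E\Delta_{H_i\setminus X_i,\;H_i\setminus X_i'}(y_i,\cdot)\\
&+\sum_iW_i't_i'\,\E\Delta_{H_i'\setminus X_i',\;H_i\setminus X_i'}(y_i,\cdot).
\end{split}
\end{equation}
The last line is a step of the walk in $H'$, with the larger graph carried along. By \emph{iterating} \eqref{eq:diff} we mean substituting it into its own last line until nothing is left of that line. This expresses $\Delta_{H',H}(x,\cdot)$ as a weighted sum, over the trajectories of the walk in $H'$, of the first two lines evaluated at the final state.

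\begin{proof}[Proof of Lemma \ref{lem:SL}]
We use induction on the number of edges of $H'$. In the first two lines of \eqref{eq:diff}, the only terms that can be positive are those with $e_i\notin H'$. They add up to at most $\sum_{e_i\notin H'}t_i\tau_H(y_i,b)$, which is the part $u=x$ of the required sum.

In the last line, the terms with $y_i\in X_i'$ vanish, and the induction hypothesis applies to the others. Because of the order we chose, the two graphs in these terms differ by no edge at $x$. So the last line is at most
\[
\sum_{(u,v)\colon u\ne x}\Big(\sum_iW_i't_i'\,\E\tau_{H_i'\setminus X_i'}(y_i,u)\Big)t_{uv}\tau_H(v,b).
\]
By \eqref{eq:jump}, the expression in parentheses is $\tau_{H'}(x,u)$.
\end{proof}

For the rest of this section all graphs are finite subgraphs of our lattice, and $\lambda\le2$. Call a symmetric function $g$ \emph{admissible} if
\[
\delta\le g\le C,\qquad\tau_p\le Cg,\qquad\tg\le Cg.
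\]
The function $g_p$ is always admissible. In case (a) of Lemma \ref{lem:lace}, so is $\delta+\psi_{d-2}$. We say that a set $A$ of vertices \emph{covers} the pair $H'\subset H$ if it contains every vertex of $H$ that is not in $H'$, and an endpoint of every edge of $H$ that is not in $H'$.

\begin{lem}\label{lem:bounds}
Let $g$ be admissible and let $A$ cover $H'\subset H$.
\begin{enumerate}
\item[(i)] The trajectories from $(y,H)$ that end at $w$ have total weight between $\tau_H(y,w)$ and $e^2\tau_H(y,w)$. Those among them whose trace contains $b$ have total weight at most $C\sum_vg(y,v)g(v,b)\tg(v,w)$.
\item[(ii)] $\Delta_{H',H}(x,b)\le C\sum_{a\in A}g(x,a)g(a,b)$.
\item[(iii)] $\tau_H(x,b,b')\le C\sum_vg(x,v)g(v,b)g(v,b')$.
\item[(iv)] If $x\in H'$, then $\tau_H(x,b,b')-\tau_{H'}(x,b,b')\le C\sum_{a\in A}Y(x,a;b,b')$, where
\[
Y(x,a;b,b')=\sum_vg(a,v)\Big[g(x,a)g(v,b)g(v,b')+g(x,v)g(a,b)g(v,b')+g(x,v)g(v,b)g(a,b')\Big].
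\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Repeated use of \eqref{eq:jump} shows that $\tau_H(y,w)$ is the sum, over the trajectories ending at $w$, of their weight times the value of $W_k$ at the final state. This value lies in $[e^{-2},1]$ because $\sum_it_i\le2$. For the second claim, sum over the jump at which $b$ joins the trace, and let $v$ be the vertex from which that jump is made. The part of the trajectory before it has weight at most $Cg(y,v)$. We have $\PP(b\in\{v\}\cup X_i)\le Cg(v,b)$. Whatever $X_i$ is, the part after it has weight at most $Cg(y_i,w)$. Finally $\sum_it_ig(y_i,w)\le2\tg(v,w)$.

(ii) If $x\in H'$ this follows from Lemma \ref{lem:SL}. If $x$ is in $H$ but not in $H'$, take $a=x$.

(iii) Apply \eqref{eq:edge} to $\mathcal E=\{x\lr b\lr b'\}$. The edge $xy$ is pivotal if $x\nlr y$ and either both $b$ and $b'$ lie in $\Cl_y$, or one lies in $\Cl_x$ and the other in $\Cl_y$. The first alternative is treated as in \eqref{eq:convex}, and we get
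\begin{equation}\label{eq:jump3}
\tau_H(x,b,b')=W_k\one\{x=b=b'\}+\sum_iW_it_i\big[\E\tau_{H_i\setminus X_i}(y_i,b,b')+S_{H_i}(x,y_i)\big],
\end{equation}
where $S_K(x,y)$ is the $\phi_K$-expectation of $\one\{b\in\Cl_x\}\tau_{K\setminus\Cl_x}(y,b')$, plus the same with $b$ and $b'$ exchanged. We have $\sum_it_iS_{H_i}(x,y_i)\le Cg(x,b)g(x,b')$. Now iterate \eqref{eq:jump3} and use (i).

(iv) Subtract the two copies of \eqref{eq:jump3} as in \eqref{eq:diff}, and iterate. The three-point function is increasing in the graph, so the analogue of the second line of \eqref{eq:diff} is again nonpositive. At a state with position $w$, two kinds of terms can be positive.

The first kind is at most $t_i[\tau_H(y_i,b,b')+S_{H_i}(w,y_i)]$ with $e_i\notin H'$. Here $w\in A$ or $y_i\in A$. By (i) and (iii), these terms add up to at most $C\sum_{a\in A}Y(x,a;b,b')$.

The second kind is $W_i't_i'[S_{H_i}-S_{H_i'}](w,y_i)$. Couple the clusters $\Cl'\subset\Cl$ of $w$ in $H_i'$ and $H_i$. Then
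\begin{multline*}
\one\{b\in\Cl\}\tau_{H_i\setminus\Cl}(y_i,b')-\one\{b\in\Cl'\}\tau_{H_i'\setminus\Cl'}(y_i,b')\\
\le\one\{b\in\Cl\setminus\Cl'\}\tau_H(y_i,b')+\one\{b\in\Cl'\}\Delta_{H_i'\setminus\Cl',\,H_i\setminus\Cl'}(y_i,b').
\end{multline*}
Since $\PP(b\in\Cl\setminus\Cl')=\Delta_{H_i'\!,H_i}(w,b)$, part (ii) applies to both terms. After summing over $i$ and over trajectories, we obtain the last two terms of $Y$, with $v=w$.
\end{proof}

\section{Proof of Lemma \ref{lem:lace}, the expansion}

Fix a box $\Omega$ containing $0$ and its neighbours, and an admissible $g$. As in \cite{HS}, the plan is to replace every two-point function of a depleted graph by $\tau_\Omega$, and to expand the error. Two kinds of functions will occur.

A \emph{fan} at $x$ is the right side of \eqref{eq:jump}, for some $H\subset\Omega$, with the factors $W$ replaced by arbitrary numbers in $[-1,1]$:
\[
c_0\delta_x+\sum_ic_it_i\,\E\tau_{H_i\setminus X_i}(y_i,\cdot).
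\]
It comes with a set $B$ that covers $H\subset\Omega$. A \emph{defect} at $x$ is a function
\[
\sum_ic_it_i\,\E\Delta_{H_i^-,H_i^+}(y_i,\cdot),\qquad|c_i|\le1,
\]
where the $xy_i$ are distinct edges and $H_i^-\subset H_i^+\subset\Omega$ are random graphs. It comes with random sets $A_i$ covering $H_i^-\subset H_i^+$ and $B_i$ covering $H_i^+\subset\Omega$. All that we need to know about a defect is
\[
\alpha(a)=\max_i\PP(a\in A_i),\qquad\alpha(a,b)=\max_i\PP(a\in A_i,\ b\in B_i).
\]

\subsection*{The two rules}
\emph{Rule 1} splits a fan. It equals the \emph{main term} $c_0\delta_x+\sum_ic_it_i\tau_\Omega(y_i,\cdot)$ plus a defect at $x$, with $H_i^-=H_i\setminus X_i$, $H_i^+=\Omega$, $A_i=B\cup\{x\}\cup X_i$ and $B_i=\emptyset$. For this defect
\begin{equation}\label{eq:rule1}
\alpha(a)\le\one\{a\in B\}+Cg(x,a),\qquad\alpha(a,b)=0.
\end{equation}

\emph{Rule 2} expands each term $\Delta_{H^-,H^+}(y,\cdot)$ of a defect. Let $A$ and $B$ be its two covers. If $y\notin H^+$, the term is zero. If $y$ is in $H^+$ but not in $H^-$, then $y\in A$, and the term is a fan at $y$ by \eqref{eq:jump}. Otherwise we iterate \eqref{eq:diff}. Consider a trajectory with trace $Z$ that ends at $w$ with the pair of graphs $H'\subset H$. Then $A$ still covers $H'\subset H$, and $B\cup Z$ covers $H\subset\Omega$. The first two lines of \eqref{eq:diff} are handled as follows.

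\emph{First line.} By Lemma \ref{lem:bounds}(ii), if $w\notin A$ then
\[
0\le W_i'-W_i\le\sum_j\big(t_j\tau_{H_j}(w,y_j)-t_j'\tau_{H_j'}(w,y_j)\big)\le C\sum_{a\in A}g(w,a)\tg(w,a).
\]
Here we used that if $e_j\notin H'$, then $y_j\in A$. Put $\ell=\delta+g\tg$. If $w\in A$, the whole first line is a fan. If $w\notin A$, we set aside the terms with $e_i\notin H'$. In both cases what remains is a fan at $w$, multiplied by a weight of at most $C\sum_{a\in A}\ell(w,a)$. Each term that was set aside is, by \eqref{eq:jump}, an average of fans at $y_i\in A$ with weight at most $t_i$. We regard these as reached by one more jump, which adds $\{w\}\cup X_i$ to the trace. The upper bounds of Lemma \ref{lem:bounds}(i) remain valid for the extended trajectories, with a larger constant.

\emph{Second line.} This is a defect at $w$, with $A_i=X_i\setminus X_i'$ and $B_i=B\cup Z\cup\{w\}\cup X_i'$. We have
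\[
\PP(a'\in A_i)\le\Delta_{H_i',H_i}(w,a'),\qquad\PP(a'\in A_i,\ b'\in X_i')\le\tau_{H_i}(w,a',b')-\tau_{H_i'}(w,a',b').
\]
So Lemma \ref{lem:bounds} gives
\begin{equation}\label{eq:rule2}
\begin{split}
\alpha(a')&\le C\sum_{a\in A}g(w,a)g(a,a'),\\
\alpha(a',b')&\le C\sum_{a\in A}\big[g(w,a)g(a,a')\one\{b'\in B\cup Z\}+Y(w,a;a',b')\big].
\end{split}
\end{equation}
The case $b'=w$ is absorbed in $Y$.

Observe that the new defect does not remember $A$. This is why the expansion stays linear in the covers.

\subsection*{The diagrams}
By \eqref{eq:jump}, $\tau_\Omega(0,\cdot)$ is a fan at $0$ with $B=\emptyset$. We apply Rule 1 to it and then proceed in rounds. In each round we apply Rule 2 to every defect that is present, and Rule 1 to every resulting fan.

Fix a vertex $z$. We claim that, starting from any defect at $x$, the fans at $z$ produced in round $n$ have total weight at most
\begin{equation}\label{eq:claim}
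\sum_a\alpha(a)Q_n(x,a)+\sum_{a,b}\alpha(a,b)Q_n'(x,a,b),
\end{equation}
for the following kernels, whose dependence on $z$ we suppress. Write
\[
P_n(x,u)=\sum_ag(u,a)Q_n(x,a),\qquad P_n'(x,u,s)=\sum_{a,b}g(u,a)g(s,b)Q_n'(x,a,b).
\]
We set $Q_1(x,a)=C\tg(x,z)\ell(z,a)$ and $Q_1'=0$, and then
\begin{align}
Q_{n+1}(x,a)={}&C\sum_w\tg(x,w)\big[\ell(w,a)P_n(w,w)+g(w,a)P_n(w,a)\big]\label{eq:Q1}\\
&+C\sum_{v,w}\tg(x,v)\tg(v,w)\big[\ell(w,a)P_n(w,v)+g(w,a)P_n'(w,a,v)\big]\label{eq:Q2}\\
&+C\sum_{v,w}\tg(x,w)g(a,v)\big[g(w,a)P_n'(w,v,v)+g(w,v)P_n'(w,a,v)+g(w,v)P_n'(w,v,a)\big],\label{eq:Q3}\\
Q'_{n+1}(x,a,b)={}&C\sum_w\tg(x,w)\Big[\ell(w,a)Q_n(w,b)+g(w,a)\sum_{a'}g(a,a')Q_n'(w,a',b)\Big].\label{eq:Q4}
\end{align}

To prove the claim, condition on $H_i^\pm$, $A_i$ and $B_i$ and apply Rule 2. By Lemma \ref{lem:bounds}(i), the trajectories from $y_i$ to $w$ have weight at most $Cg(y_i,w)$. This becomes $C\tg(x,w)$ after summation against $t_i$, which settles $n=1$.

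For the induction step, apply \eqref{eq:claim} to the defects created in the first round, and insert \eqref{eq:rule1} and \eqref{eq:rule2}. In each of \eqref{eq:Q1}, \eqref{eq:Q2} and \eqref{eq:Q4}, the first term comes from the fans and the second from the second line of \eqref{eq:diff}. The indicator of $B_i$ gives \eqref{eq:Q4}. The indicator of the trace gives \eqref{eq:Q2}, by the second part of Lemma \ref{lem:bounds}(i). The diagram $Y$ gives \eqref{eq:Q3}. The term $g(x,a)$ of \eqref{eq:rule1} and the first bound in \eqref{eq:rule2} give \eqref{eq:Q1}.

Our initial defect has $\alpha(a)\le Cg(0,a)$. So the total weight of all fans at $z$, other than the first one, is at most
\[
V(z)=C\sum_{n\ge1}P_n(0,0).
\]
We show below that $\sum_zV(z)<\infty$. By Lemma \ref{lem:bounds}(ii), any defect is bounded pointwise by $C\sum_{a,z}\alpha(a)Q_1(x,a)$. The same induction therefore bounds the defects left after $n$ rounds by $C\sum_zP_{n+1}(0,0)$, which tends to $0$. Collecting the main terms, we get
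\[
\tau_\Omega(0,\cdot)=\Pi_0^\Omega+\sum_y\Pi_1^\Omega(y)\tau_\Omega(y,\cdot).
\]
The first fan has $0\le1-W_i\le C\tg(0)$. Hence
\begin{equation}\label{eq:R}
|\Pi_0^\Omega-\delta|+\lambda^{-1}|\Pi_1^\Omega-\lambda D|\le C\tg(0)(\delta+D)+V+D*V,
\end{equation}
where we also used $D(0)\le\tg(0)$. The right side is summable and does not depend on $\Omega$. Letting $\Omega\nearrow\Z^d$ along a subsequence gives \eqref{eq:lace}. Since $\tau_p$ is symmetric, we may average $\Pi_0$ and $\Pi_1$ over the symmetries. It remains to estimate $V$.

\subsection*{Case (a)}
Take $g=\delta+\psi_{d-2}$, so that $\tg$ is comparable to $\psi_{d-2}$. The estimate is of the type used in \cite{HHS}. It says that a rung joining two lines can be removed at the price of a factor $\beta$. Precisely, if one of $f,f'$ is $g$ and the other is $\tg$, then
\begin{equation}\label{eq:rung}
\sum_{w,v}\tg(x,w)f(w,x')\cdot f'(w,v)\cdot g(u,v)g(v,u')\le C\beta\,\tg(x,x')g(u,u').
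\end{equation}
Indeed, $w$ is at distance at least $\frac12|x-x'|$ from one of $x$ and $x'$, and similarly for $v$. This gives
\[
\tg(x,w)f(w,x')\le C\tg(x,x')\big[f(w,x)+f(w,x')\big],\qquad g(u,v)g(v,u')\le Cg(u,u')\big[g(v,u)+g(v,u')\big].
\]
What is left is a triangle $\tg*g*g$, which is at most $C\beta$ when $d>6$. The second inequality also shows that $g*\ell\le Cg$.

We prove by induction that $P_n\le\varepsilon_n\Phi$ and $P_n'\le\varepsilon_n'\Psi$, where
\[
\Phi(x,u)=\tg(x,z)g(u,z),\qquad\Psi(x,u,s)=\sum_r\tg(x,r)g(u,r)\tg(r,z)g(s,z).
\]
We have $\varepsilon_1=C$ and $\varepsilon_1'=0$. Multiply \eqref{eq:Q1}--\eqref{eq:Q4} by $g(u,a)$, and \eqref{eq:Q4} also by $g(s,b)$, and sum over $a$ and $b$.
\begin{itemize}
\item In \eqref{eq:Q1}, both terms are at most $C\varepsilon_n\sum_{w,a}\tg(x,w)\tg(w,z)g(w,a)g(u,a)g(a,z)$. Removing the rung $wa$ leaves $C\beta\varepsilon_n\Phi$.
\item The first term of \eqref{eq:Q2} is at most $C\varepsilon_n\sum_{v,w}\tg(x,v)g(v,z)\tg(v,w)g(u,w)g(w,z)$. Removing the rung $vw$ leaves $C\beta\varepsilon_n\Phi$. In the second term we first remove the rung $wa$, which joins the lines $v,w,r$ and $u,a,r$. This brings us back to the diagram of the first term.
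\item In the three terms of \eqref{eq:Q3} we remove a rung from the midpoint of the line $w,r,z$. In the first term it is $rv$, attached to the line $a,v,z$. In the second it is $ra$, attached to $v,a,u$. In the third it is $rv$, attached to $w,v,a$. Each time we are left with the diagram of \eqref{eq:Q1}.
\item The first term of \eqref{eq:Q4} is at most $C\varepsilon_n\Psi$. Removing the rung $wa$ from the second leaves $C\beta\varepsilon_n'\Psi$.
\end{itemize}
So we may take $\varepsilon_{n+1}=C\beta(\varepsilon_n+\varepsilon_n')$ and $\varepsilon_{n+1}'=C(\varepsilon_n+\beta\varepsilon_n')$. These decay geometrically when $L$ is large. Therefore $V\le C\tg g\le C\beta(\delta+\psi_{2d-4})$, and (a) follows from \eqref{eq:R}.

\subsection*{Case (b)}
Take $g=g_p$, and note that $\ell\le Cg$. Define
\[
\pi_n=\sup_{x,u_0}\sum_ug(u_0,u)\Big[\sum_zP_n(x,u)+\sup_s\sum_zP_n'(x,u,s)\Big].
\]
Since $g\ge\delta$, the number $\pi_n$ also bounds $\sum_zP_n$ and $\sum_zP_n'$ at any arguments. In the first term of \eqref{eq:Q3} we use $\sum_vg(a,v)\sum_zP_n'(w,v,v)\le\pi_n$, and in all other terms we use the supremum bound. In each term, what remains is a convolution of at most five lines from $x$ to $u_0$, the first of which is $\tg$. Hence $\pi_1\le CU$ and $\pi_{n+1}\le CU\pi_n$.

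In round $n$, the displacement $z-x$ is the sum of the displacements along at most $2n$ of the lines $\tg$. So $|z-x|^2$ is at most $2n$ times the sum of their squares. The definition of $U$ allows for such a weight on one line. Thus
\[
\sum_z(1+|z|^2)V(z)\le C\sum_{n\ge1}n^2(CU)^n\le Cd^{-1/4}.
\]
Since $\tg(0)\le U$, (b) follows from \eqref{eq:R}.\qed

\section{Proof of Lemma \ref{lem:dec}, with Banach algebras}\label{sec:banach}

The argument is that of \cite{BHK}, adapted so that the constants do not depend on $L$. Splitting a convolution according to whether $|y|\ge|x|/2$ shows that
\begin{equation}\label{eq:alg}
\|f*f'\|\le C\|f\|\|f'\|,\qquad|f|*(\delta+\psi_{d-2})\le C\|f\|(\delta+\psi_{d-2}).
\end{equation}

In place of an Edgeworth expansion we use a standard estimate on finite differences. For $n\ge5$, $0\le j\le3$ and $r=L\sqrt n$, any difference of order $j$ satisfies
\begin{equation}\label{eq:heat}
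|\nabla^jD^{*n}(x)|\le Cr^{-d-j}e^{-c|x|/r}.
\end{equation}
(Since $D$ is a product measure, it suffices to consider one coordinate. Shift the contour of the Fourier integral by $i/r$. On the shifted contour the $n$-th power of the Dirichlet kernel is at most $C(1+cL^2k^2)^{-n/2}$ in absolute value.) In particular $\|D^{*n}\|\le C$. By unimodality and Chebyshev's inequality, $D^{*n}(0)\ge cr^{-d}$, so \eqref{eq:heat} also gives $D^{*n}(x)\ge cr^{-d}$ for $|x|\le cr$. Summing over $n$ shows that $G$ is comparable to $\delta+\psi_{d-2}$.

Let $\rho=\Pi_1-\mu D$. It is symmetric and has sum zero. Since $2d-4\ge d+3$, it satisfies $|\rho|\le C\beta(\delta+\psi_{d+3})$. We claim that
\begin{equation}\label{eq:rhoG}
\|\rho*G_\mu\|\le C\beta.
\end{equation}
Choose $\sigma=O(\beta)$ so that $\rho'=\rho-\sigma(\delta-D)$ has $\sum_x|x|^2\rho'(x)=0$. The function
\[
(\delta-D)*G_\mu=\delta-(1-\mu)\sum_{n\ge1}\mu^{n-1}D^{*n}
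\]
has bounded norm, so it is enough to treat $\rho'$. This function obeys the same bound as $\rho$, and by symmetry it annihilates all polynomials of degree at most $2$.

In $\sum_y\rho'(y)D^{*n}(x-y)$ we may therefore subtract from $D^{*n}(x-y)$ its discrete Taylor polynomial of degree $2$ in $y$. For $|y|\le r$, the remainder is at most $C|y|^3r^{-d-3}e^{-c|x|/r}$ by \eqref{eq:heat}. For $|y|>r$, we estimate the function and the polynomial separately, the latter by $C|y|^2r^{-d-2}e^{-c|x|/r}$. Altogether, for $n\ge5$,
\[
|\rho'*D^{*n}(x)|\le C\beta L^{-d}\log n\,\big(\sqrt n+|x|/L\big)^{-d-3}.
\]
The sum of the right side over $n$ is at most $C\beta\psi_{d+1/2}(x)$. The terms with $n\le4$ are covered by \eqref{eq:alg}. This proves \eqref{eq:rhoG}.

Now $\delta-\Pi_1=(\delta-\mu D)*(\delta-\rho*G_\mu)$, and by \eqref{eq:alg} and \eqref{eq:rhoG} the second factor can be inverted by a Neumann series. As $\tau_p\in\ell^1$, equation \eqref{eq:lace} gives $\tau_p=f*G_\mu$ with $f=\Pi_0*(\delta-\rho*G_\mu)^{-1}$. Then $\|f-\delta\|\le C\beta$, and the bound on $\tau_p-G_\mu$ follows from \eqref{eq:alg}.\qed

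\section{Proof of Lemma \ref{lem:exp}, with a ghost}

For percolation these implications are due to \cite{AN,BA}. We follow \cite{AN} for the susceptibility. The arguments of \cite{BA} use differential inequalities that we do not have, so for the magnetisation we argue from \eqref{eq:diff} instead.

Throughout, $g=g_p$ and $T=T(p)$, so that $\sum_xg(x)=2\chi$ and $1/N\le T\le\varepsilon_0$. Note that $\lambda_c\ge1$, because \eqref{eq:jump} gives $\tau_p\le\sum_n\lambda^nD^{*n}$.

\subsection*{The susceptibility}
The bound $\chi(p)\ge c/(\lambda_c-\lambda)$ follows from \eqref{eq:chiup}. For the converse, differentiate \eqref{eq:edge} in $t_e$, where $e=uv$. In the notation used there, the derivative is at least
\[
\tfrac14\big[\phi(e\text{ is pivotal})+(q-1)\operatorname{Cov}_\phi(\mathcal E,\,u\lr v)\big].
\]
The covariance is nonnegative by the FKG inequality. Also $\phi$ is $\phi_H$ conditioned on $e$ being closed. Hence
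\[
\frac{d}{d\lambda}\tau_\Omega(0,x)\ge\frac14\sum_{u\ne v}D(u,v)\,\phi_\Omega(0\lr u,\ v\lr x,\ u\nlr v).
\]
Condition on $\Cl_0$ and use Lemma \ref{lem:bounds}(ii). The last probability is at least
\[
\tau_\Omega(0,u)\tau_\Omega(v,x)-C\sum_a\tau_\Omega(0,u,a)g(v,a)g(a,x).
\]
By Lemma \ref{lem:bounds}(iii), the subtracted terms add up to at most $CT\chi^2$ when we sum over $u,v,x$. Integrating in $\lambda$ and letting $\Omega\nearrow\Z^d$, we get $\chi(p_2)-\chi(p_1)\ge c\int_{\lambda_1}^{\lambda_2}\chi^2\,d\lambda$ for $p_1<p_2<p_c$. Since $\chi$ is continuous, this gives $\chi(p)\le C/(\lambda_c-\lambda)$.

\subsection*{The ghost}
Let $\Omega^h$ be $\Omega$ together with a new vertex $\partial$, joined to each site by an edge with $t=h\in(0,1)$. Let $M=M(\lambda,h)$ be the increasing limit of $\tau_{\Omega^h}(0,\partial)$. Then $M\ge h$, and $\tau_H(x,\partial)\le M$ for all $H\subset\Omega^h$ and $x\ne\partial$. The lattice edges dominate $\phi_\Omega$, and each ghost edge is open with conditional probability at least $h$. So
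\begin{equation}\label{eq:tail}
M(\lambda,h)\ge\big(1-(1-h)^n\big)\,\phi_p^0(|\Cl_0|\ge n)\qquad\text{for all }n.
\end{equation}

We need a refinement of Lemma \ref{lem:SL} for $b=\partial$. Let $H'\subset H$ both contain $\partial$, and consider the walk in $H'$ that lists the ghost edge first among the edges of $H'$ at each vertex. For $x,u\ne\partial$, let $\kappa(x,u)$ be the weight of the trajectories from $x$ that end at their first visit to $u$, and that have neither visited nor deleted $\partial$. The last line of \eqref{eq:diff}, evaluated at $\partial$, vanishes when $y_i=\partial$ or $\partial\in X_i'$. So the proof of Lemma \ref{lem:SL} gives
\begin{equation}\label{eq:SLghost}
\Delta_{H',H}(x,\partial)\le\sum_{(u,v)\colon u\ne\partial}\kappa(x,u)\,t_{uv}\,\tau_H(v,\partial).
\end{equation}
Removing $\partial$ increases the $W_i$ and stochastically decreases the $X_i$. By induction on the number of edges and \eqref{eq:jump}, it follows that $\kappa(x,u)\le\tau_{H'\setminus\{\partial\}}(x,u)$. Consequently, if $p<p_c$ and $A\subset\Z^d$ covers $H\subset\Omega^h$, then for $y\in\Omega$,
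\begin{equation}\label{eq:deplete}
\tau_H(y,\partial)\ge\tau_{\Omega^h}(y,\partial)-CM\sum_{a\in A}g(y,a).
\end{equation}

\subsection*{The critical magnetisation}
We claim that
\begin{equation}\label{eq:delta}
(2-q)\,M(\lambda_c,h)^2\le Ch.
\end{equation}
Each $\tau_{\Omega^h}(0,\partial)$ is continuous in $\lambda$, so it suffices to prove this uniformly in $\lambda\in[\frac34,\lambda_c)$.

Iterate \eqref{eq:diff} for the pair $\Omega\subset\Omega^h$, starting at $0$, and evaluate at $\partial$. The left side is nonnegative. In the first line of \eqref{eq:diff}, only the ghost edges contribute positively, and by Lemma \ref{lem:bounds}(i) their total is at most $Ch\chi$. So the second line, summed over all trajectories, is at most $Ch\chi$ in absolute value. We now bound it from below.

Consider a trajectory with trace $Z$ that ends at $x$ with the graphs $H'\subset H$. These differ only in the ghost. Let $i,j$ run over the lattice edges that remain at $x$. The second line has absolute value
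\begin{equation}\label{eq:kill}
(2-q)\sum_iW_i't_i\sum_{S\subset\Omega}\nu_i(S)\,\tau_{H_i\setminus S}(y_i,\partial),\qquad\nu_i(S)=\phi_{H_i'}(\Cl_x=S)-\phi_{H_i}(\Cl_x=S).
\end{equation}
Each of the two probabilities is the probability that all edges leaving $S$ are closed, times a common factor. So $\nu_i\ge0$ by monotonicity. The total mass of $\nu_i$ is $m_i=\tau_{H_i}(x,\partial)\le M$. Conditioning on $\Cl_\partial$ and using Lemma \ref{lem:bounds}(ii), we get
\[
\sum_{S\ni a}\nu_i(S)=\tau_{H_i'}(x,a)-\phi_{H_i}(x\lr a,\ x\nlr\partial)=\E\Delta_{H_i'\setminus\Cl_\partial,\,H_i'}(x,a)\le CM(g*g)(x,a).
\]
Put
\[
\eta=T+\sum_{a\in Z}g(x,a)+\max_{y\sim x}\Big(1-\frac{\tau_{\Omega^h}(y,\partial)}M\Big),
\]
where the maximum is over all lattice neighbours of $x$. Applying \eqref{eq:deplete} with $A=Z\cup S$ gives
\[
\sum_it_i\sum_S\nu_i(S)\tau_{H_i\setminus S}(y_i,\partial)\ge M\sum_it_im_i-CM^2\eta.
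\]
Next we bound $m_i$. Under $\phi_{H_i}$, the edges away from $x$ dominate $\phi_{H\setminus\{x\}}$. Given these edges, the edges $e_j$ with $j>i$ dominate independent edges that are open with probability $t_j$. Since $\sum_jt_j\le2$, we obtain from \eqref{eq:deplete}
\[
m_i\ge c\sum_{j>i}t_j\,\tau_{H\setminus\{x\}}(y_j,\partial)\ge cM\sum_{j>i}t_j-CM\eta.
\]
Finally $\sum_jt_j\ge\frac34-C\eta$ and $\sum_jt_j^2\le CT$, so that $\sum_{i<j}t_it_j\ge c-C\eta$. As $W_i'\ge e^{-2}$, the quantity \eqref{eq:kill} is at least $(2-q)M^2(c-C\eta)$.

Now sum over trajectories and let $\Omega\nearrow\Z^d$. By Lemma \ref{lem:bounds}(i), their total weight is between $\chi-o(1)$ and $C\chi$. The last term of $\eta$ contributes $o(1)$ by dominated convergence. The middle term contributes at most
\[
C\sum_{v,x,a}g(0,v)g(v,a)\tg(v,x)g(x,a)\le CT\chi.
\]
Therefore $(2-q)M^2(c-CT)\chi\le Ch\chi$, which proves \eqref{eq:delta} if $\varepsilon_0$ is small.

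\subsection*{The case $q<2$}
From now on constants may depend on $q$. By \eqref{eq:tail} and \eqref{eq:delta} with $h=1/n$, we have $\phi^0_{p_c}(|\Cl_0|\ge n)\le Cn^{-1/2}$. For $p<p_c$, the second moment of $|\Cl_0|$ is at most $C\chi(p)^3$ by Lemma \ref{lem:bounds}(iii). So Cauchy--Schwarz gives
\[
\chi(p)\le C_1\sqrt n+\big(C\chi(p)^3\,\phi^0_{p_c}(|\Cl_0|>n)\big)^{1/2}.
\]
Choosing $p$ with $\chi(p)=2C_1\sqrt n$ gives the matching lower bound on the tail.

To bound $\theta$, let $H'$ be $\Omega^h$ at $\lambda_c$. Let $H$ be obtained by adding parallel edges so as to raise the parameter to $\lambda_c+s$. Take $h$ so small that $M_c=M(\lambda_c,h)\le\frac12$. A trajectory counted by $\kappa(0,u)$ still has the edge $u\partial$ available. It jumps along this edge without deleting $\partial$ with weight at least $\frac12h(1-M_c)$. By \eqref{eq:jump}, the trajectories that end at their first visit to $\partial$ have total weight $\tau_{H'}(0,\partial)$. Hence
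\[
\sum_u\kappa(0,u)\le4M_c/h.
\]
The new edges at each vertex have total weight at most $Cs$. Inserting this in \eqref{eq:SLghost} and letting $\Omega\nearrow\Z^d$, we get
\[
M(\lambda_c+s,h)\le M_c+\frac{CsM_c}h\,M(\lambda_c+s,h).
\]
Take $h=(C_2s)^2$, with $C_2$ large and $s$ small. By \eqref{eq:delta}, the fraction is at most $\frac12$, so $M(\lambda_c+s,h)\le2M_c\le Cs$. By \eqref{eq:tail}, the free measure at $\lambda_c+s$ percolates with probability at most $Cs$. Since $\theta(p)\le\phi^0_{p'}(0\lr\infty)$ for all $p'>p$, we conclude that
\[
\theta(p)\le C(p-p_c)\qquad\text{for all }p\ge p_c.
\]
In particular $\theta(p_c)=0$, which gives part (1). The lower bound on $\theta$ is the one quoted from \cite{DRT}.

\subsection*{The case $q=2$}
Here $\tau_{p_c}$ is the critical two-point function of the Ising model with free boundary conditions. For $p<p_c$ we have $\sum_x\tau_p(x)^2\le1+2T$, because $\tau_p\le\delta+\lambda D*\tau_p$. Hence $\tau_{p_c}(x)\to0$ as $|x|\to\infty$. The theorem of \cite{ADS} says that, for a translation-invariant ferromagnetic Ising model on $\Z^d$ with summable couplings and connected interaction graph, absence of long-range order in the critical free state implies that the critical spontaneous magnetisation vanishes. So $\theta(p_c)=0$.\qed

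\subsection*{Remarks}
\begin{enumerate}
\item Lemma \ref{lem:SL} needs no small parameter, and the proof of \eqref{eq:chiup} works near $p_c$ on $\Z^d$ for every $d\ge2$. So $\chi(p)\ge c/(p_c-p)$ for all $d\ge2$ and all $1\le q\le2$. Moreover, for every box $\Omega\ni0$,
\[
\sum_{u\in\Omega,\ v\notin\Omega}\tau_\Omega(0,u)\,t_{uv}\ge1\qquad\text{at }p=p_c.
\]
Otherwise the sum would be less than $1$ slightly above $p_c$, and iterating Lemma \ref{lem:SL} would give $\chi<\infty$ there. Thus $\tau_{p_c}$ does not decay exponentially in any dimension. We do not prove that $\theta(p_c)=0$ for $3\le d\le6$.

\item Lemma \ref{lem:SL} fails for every $q>2$. Let $H$ consist of two parallel edges from $x$ to $b$, and let $H'$ keep only the first. By \eqref{eq:edge},
\[
\tau_H(x,b)=\frac{t_1+t_2+(q-2)t_1t_2}{1+(q-1)t_1t_2},
\]
whereas the lemma would give $\tau_H(x,b)\le t_1+t_2+t_1t_2\tau_H(x,b)$. These are incompatible when $t_1$ and $t_2$ are small. We do not address the other half of the conjecture, discontinuity for all real $q>2$.

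\item The constants $d_0$ and $L_0$ do not depend on $q$, and neither do the estimates in part (2) of the theorem. The factor $2-q$ matters only in \eqref{eq:delta}. It vanishes at the Ising point, where the exponents of the magnetisation change.
\end{enumerate}

\end{document}
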